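\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{thmone}{Theorem 1}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\numberwithin{equation}{section}

\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\su}{\mathfrak{su}(2)}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}

\title[The Yamabe invariant of $\CP\#\CP$]{The Yamabe invariant of $\CP\#\CP$ via non-abelian monopoles}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
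We show that every conformal class on $\CP\#\CP$ has Yamabe constant strictly less than $12\sqrt2\pi$, the value for the Fubini-Study metric. It follows that the Yamabe invariant of $\CP\#\CP$ equals $12\sqrt2\pi$ and is not attained. For this manifold, the result closes the gap in the 1998 estimates of Gursky and LeBrun. Modified Yamabe metrics are used twice to turn conformally invariant integral bounds into pointwise ones. For a conformal class violating the inequality, these bounds exclude certain $SO(3)$ monopoles, whose existence is forced by a mod $2$ invariant.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{CGZ}, Chang, Gursky and Zhang characterized $\CP$ by a conformally invariant pinching condition. Their argument starts by controlling $L^2$-norms of curvature through characteristic numbers. It then passes to a \emph{modified Yamabe metric}, in which the scalar curvature is compared pointwise with the self-dual Weyl curvature. Here we apply this idea to the curvature of auxiliary bundles in order to compute a Yamabe invariant. We first recall the definitions.

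The Yamabe constant of a closed Riemannian four-manifold $(M^4,g)$ is
\begin{align} \label{Ydef}
Y(M^4,[g]) = \inf_{u \neq 0} \frac{\int \big( 6|\nabla u|^2 + R_g u^2 \big)\,dv_g}{\big( \int u^4\,dv_g \big)^{1/2}},
\end{align}
where $R_g$ is the scalar curvature. The Yamabe invariant of the smooth manifold is
\begin{align*}
\cY(M^4) = \sup_{[g]} Y(M^4,[g]).
\end{align*}
It is positive exactly when $M^4$ carries a metric of positive scalar curvature, and it never exceeds $\cY(S^4) = 8\sqrt6\pi$.

In the positive case exact values are scarce, since an upper bound must hold in every conformal class; see \cite{LeB23} for a discussion. LeBrun \cite{LeB97} proved that $\cY(\CP) = Y(\CP,[g_{FS}]) = 12\sqrt2\pi$, where $g_{FS}$ is the Fubini-Study metric. Gursky and LeBrun \cite{GL98} gave a second proof using spin$^c$ Dirac operators, and extended the estimate to connected sums:

\begin{thmone}
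For $k = 1,2,3$, the connected sum $k\CP$ of $k$ copies of $\CP$ with its complex orientation satisfies
\begin{align} \label{GLbound}
12\sqrt2\pi \leq \cY(k\CP) \leq 4\pi\sqrt{2k+16}.
\end{align}
\end{thmone}

The lower bound comes from Kobayashi's connected sum inequality \cite{Kob87}. For $k=2$ the two sides of (\ref{GLbound}) are approximately $53.3$ and $56.2$, and to our knowledge neither has been improved. Our main result determines the answer.

\begin{thmA}
Every Riemannian metric $g$ on $\CP\#\CP$ satisfies
\begin{align*}
Y(\CP\#\CP,[g]) < 12\sqrt2\pi.
\end{align*}
\end{thmA}

\begin{thmB}
The Yamabe invariant of $\CP\#\CP$ is $12\sqrt2\pi$, and no conformal class attains it.
\end{thmB}

\noindent {\bf Remarks.}
\begin{enumerate}
\item As far as we know, $S^4$ and $\CP$ were the only simply connected four-manifolds whose Yamabe invariant is positive and had been computed.

\item In dimension three, Bray and Neves \cite{BN04} computed the invariant of $\RP^3$. The recent preprints \cite{Lor26}, \cite{MWYZ26} treat further spherical space forms by means of Poincar\'e-Einstein fillings. No smooth filling exists in our case, because the signature is non-zero.
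\end{enumerate}

\vskip.1in

The upper bound in (\ref{GLbound}) uses the spin$^c$ structure with first Chern class $(3,1,\dots,1)$. The entries $1$ account for the loss, and they cannot be dropped because $\CP$ is not spin. We therefore twist the spinors by a non-abelian connection, obtained from the $SO(3)$ monopole equations of Pidstrigach-Tyurin \cite{PT95} and Okonek-Teleman \cite{OT96}:
\begin{align} \label{mono}
F_A^+ = \mu(\Phi), \qquad D_{A,B}\Phi = 0.
\end{align}
Here $A$ is a connection on an $SO(3)$-bundle $P$, $B$ is a fixed unitary connection on a line bundle $L$, $\Phi$ is a twisted positive spinor, and $\mu$ is a quadratic map. The definitions are given in Section \ref{Prelim}.

\begin{thmC}
Let $X = \CP\#\CP$, and let $c_1(L) = (2,0)$ in the standard basis of $H^2(X;\mathbb{Z})$. For every metric $g$ and every $B$, the equations (\ref{mono}) have a smooth solution on some bundle $P$ with $w_2(P) = w_2(X)$ and $p_1(P) \geq -2$.
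\end{thmC}

Theorem A follows from Theorem C in two steps, each using the modified Yamabe problem of \cite{Gur00}, \cite{GL98}, \cite{CGZ}. (A version for Yang-Mills connections appears in \cite{GKS18}.) Suppose $Y(X,[g]) \geq 12\sqrt2\pi$. We first choose a conformal metric whose scalar curvature dominates a multiple of the curvature of $B$. In this metric every solution of (\ref{mono}) has $\int |F_A^+|^2 < \pi^2$. The Chern-Weil formula then forces $p_1(P) = -2$ and $\int |F_A^-|^2 < 3\pi^2$. This is exactly the bound needed to choose a second conformal metric, in which the Dirac operator coupled to $A$ has no cokernel. But the index of this operator is $-1$. The Ricci flow, which is the other ingredient of \cite{CGZ}, is not needed.

To prove Theorem C, we show that the one-dimensional moduli space of solutions with $p_1(P) = -2$ carries a non-zero mod $2$ homology class. The class is detected by the determinant line of a real Dirac operator, a device due to Donaldson \cite{Don86}; see also \cite{AMR95}. The construction is modeled on the torsion instanton invariants of Fintushel-Stern \cite{FS93} and Sasahira \cite{Sas08}. We remove the lower Uhlenbeck strata, including their reducible solutions, by perturbations that break the circle symmetry of (\ref{mono}). The class is then computed by adapting the gluing method of \cite[Chapter 7]{DK90}.

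Our argument does not cover three or more summands, but it supports the following expectation.

\begin{conjecture}
$\cY(k\CP) = 12\sqrt2\pi$ for every $k \geq 1$.
\end{conjecture}

\section{Preliminaries} \label{Prelim}

In this section $(M,g)$ is a closed, oriented, simply connected Riemannian four-manifold with signature $\tau(M)$. We write $\|\cdot\|_s$ for the $L^s$-norm.

\subsection{Twisted spinors}
Call an $SO(3)$-bundle $P$ \emph{admissible} if $w_2(P) = w_2(M)$. Such bundles are classified by $p_1(P)$, which can be any integer congruent to $\tau(M)$ mod $4$ \cite{DW59}.

Locally, $P$ lifts to an $SU(2)$-bundle $E$ of complex rank two, and $M$ has spinor bundles $S^\pm$. For admissible $P$ the products $S^\pm \otimes E$ exist globally. Both factors are quaternionic, so $S^\pm \otimes E$ is the complexification of a real bundle $V^\pm$ of rank four. A \emph{gauge transformation} is a section of $P \times_{\mathrm{Ad}} SU(2)$.

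We use the norm $|\xi|^2 = -\frac12 \operatorname{tr} \xi^2$ on $\su$, and $|\alpha|^2 = \sum_{i<j} \alpha_{ij}^2$ on two-forms. The Chern-Weil formula for a connection $A$ on $P$ is then
\begin{align} \label{CW}
\pi^2 p_1(P) = \|F_A^+\|_2^2 - \|F_A^-\|_2^2.
\end{align}
Let $\cl$ denote Clifford multiplication. The real Dirac operator $D_A : \Gamma(V^+) \to \Gamma(V^-)$ satisfies
\begin{align}
\operatorname{ind}_{\mathbb{R}} D_A &= \tfrac14 \big( p_1(P) - \tau(M) \big), \label{index} \\
D_A D_A^* &= \nabla^*\nabla + \tfrac14 R + \cl(F_A^-). \label{Wminus}
\end{align}

Next let $L$ be a Hermitian line bundle, with a unitary connection $B$ of curvature $i\beta$. Write $D_{A,B}$ for the Dirac operator on sections of $S^+ \otimes E \otimes L$. Its complex index is $\frac14(p_1(P) - \tau(M)) + c_1(L)^2$, and
\begin{align} \label{Wplus}
D_{A,B}^* D_{A,B} = \nabla^*\nabla + \tfrac14 R + \cl(F_A^+) + \cl(i\beta^+).
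\end{align}
For $\Phi \in S^+ \otimes E \otimes L$, define $\mu(\Phi) \in \Lambda^+ \otimes \su$ by
\begin{align*}
\langle \mu(\Phi), F \rangle = \langle \cl(F)\Phi, \Phi \rangle \quad \text{for all } F \in \Lambda^+ \otimes \su.
\end{align*}

\begin{lemma} \label{algebra}
The operator norm of $\cl(i\beta^+)$ is $\sqrt2|\beta^+|$, and that of $\cl(F_A^\pm)$ is at most $\sqrt6|F_A^\pm|$. Moreover,
\begin{align} \label{proper}
|\mu(\Phi)| \geq \sqrt2 |\Phi|^2,
\end{align}
with equality if $\Phi$ is a decomposable tensor.
\end{lemma}

\begin{proof}
A unit form in $\Lambda^\pm$ acts on $S^\pm$ with eigenvalues $i\sqrt2$ and $-i\sqrt2$. This gives the first claim. By the singular value decomposition, $F_A^\pm = \sum_{a=1}^3 s_a\, \omega_a \otimes \xi_a$ for orthonormal bases $\omega_a$ and $\xi_a$. Its operator norm is thus at most $\sqrt2 \sum |s_a| \leq \sqrt6 |F_A^\pm|$.

Similarly, $\Phi = c_1 f_1 \otimes e_1 + c_2 f_2 \otimes e_2$ for unitary bases $f_j$ of $S^+$ and $e_j$ of $E \otimes L$. Choose unit elements with $\cl(\omega) = \sqrt2\operatorname{diag}(i,-i)$ and $\xi = \operatorname{diag}(-i,i)$. Then $\cl(\omega \otimes \xi)\Phi = \sqrt2\Phi$, which proves (\ref{proper}). If $c_2 = 0$, the other components of $\mu(\Phi)$ vanish.
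\end{proof}

\subsection{The monopole equations}
For $z = (A,\Phi)$, put
\begin{align*}
\cF(z) = \big( F_A^+ - \mu(\Phi),\ D_{A,B}\Phi \big),
\end{align*}
so that (\ref{mono}) reads $\cF(z) = 0$. Let $\cD$ be the linearization of $\cF$ at $z$, and let $d^0\xi = (-d_A\xi, \xi\Phi)$ be the infinitesimal gauge action. Equivariance gives
\begin{align} \label{equiv}
\cD d^0 \xi = \xi \cdot \cF(z).
\end{align}
The operator $(d^0)^* \oplus \cD$ is elliptic. Its real index is the sum of the instanton and Dirac indices:
\begin{align} \label{dim}
d(P) = -2p_1(P) - 3(1 + b_2^+(M)) + \tfrac12 \big( p_1(P) - \tau(M) \big) + 2c_1(L)^2.
\end{align}

We also need the perturbed equations
\begin{align} \label{pert}
F_A^+ = \mu(\Phi) + K(\Phi), \qquad D_{A,B}\Phi = T\Phi.
\end{align}
Here $T$ and $K$ are smooth fields of $SU(2)$-equivariant maps
\begin{align*}
T : S^+ \otimes \mathbb{C}^2 \otimes L \to S^- \otimes \mathbb{C}^2 \otimes L, \qquad K : S^+ \otimes \mathbb{C}^2 \otimes L \to \Lambda^+ \otimes \su.
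\end{align*}
The map $T$ is real-linear, and $K$ is real-quadratic with $|K(\Phi)| \leq \frac12|\Phi|^2$. By equivariance, one pair $(T,K)$ defines (\ref{pert}) on all admissible bundles at once.

\subsection{Compactness}
We use the following results of Uhlenbeck \cite{Uhl82}, \cite{Uhl85}; see also \cite{Weh04}.

\begin{theorem} \label{Uhl}
(i) A connection on the four-ball with $\|F_A\|_2$ small has a gauge $A = d + a$ in which $d^*a = 0$ and $\|a\|_{W^{1,2}} \leq C\|F_A\|_2$.

(ii) On a compact $n$-manifold, possibly with boundary, let $s > n/2$. A sequence of connections with $\|F_A\|_s$ bounded has a subsequence converging weakly in $W^{1,s}$ modulo gauge. If the manifold is simply connected and $\|F_A\|_s$ is small, then $A = d + a$ in some trivialization, with $\|a\|_{W^{1,s}} \leq C\|F_A\|_s$.

(iii) A connection on the punctured four-ball with $F_A \in L^2$ is gauge equivalent to a $W^{1,2}$ connection on the ball.
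\end{theorem}

In the gauge of (i) we have $d^+a + (a \wedge a)^+ = F_A^+$. Apply the $W^{1,3}$-estimate for $d^* \oplus d^+$ to a cut-off of $a$. Since $\|a\|_4$ is small and $W^{1,3} \subset L^{12}$, the quadratic term can be absorbed, and we obtain
\begin{align} \label{interior}
\|a\|_{W^{1,3}(B_{1/2})} \leq C \big( \|F_A\|_{L^2(B_1)} + \|F_A^+\|_{L^\infty(B_1)} \big).
\end{align}

The next result is the compactness theorem of Feehan-Leness \cite{FL98}. We include the argument because our perturbations differ from theirs.

\begin{proposition} \label{compact}
Let $(A_j,\Phi_j)$ solve (\ref{pert}) on $P$, for smoothly converging data $(g_j,B_j,T_j,K_j)$. Modulo gauge, a subsequence converges smoothly off a finite set to a smooth solution of the limiting equations on an admissible bundle $P'$, with $p_1(P') \geq p_1(P)$. If equality holds, the convergence is smooth on all of $M$.
\end{proposition}

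\begin{proof}
The covariant derivative of $T$ does not involve $A$, so $|D_{A,B}^*(T\Phi)| \leq C(|\Phi| + |\nabla\Phi|)$. By (\ref{proper}), $\langle \mu + K, \mu \rangle \geq |\Phi|^4$. Hence (\ref{Wplus}) gives
\begin{align} \label{maxprin}
-\tfrac12 \Delta |\Phi|^2 + |\Phi|^4 \leq C|\Phi|^2.
\end{align}
When $T = 0$, the constant depends only on $\sup|\beta^+|$ and a lower bound for $R$. The maximum principle bounds $\Phi_j$ and $F_{A_j}^+$ uniformly, and then (\ref{CW}) bounds $\|F_{A_j}\|_2$.

Pass to a subsequence. Away from the finitely many points where curvature concentrates, (\ref{interior}) and elliptic bootstrapping give smooth convergence modulo gauge. Near a concentration point, Theorem \ref{Uhl} puts the limit in a $W^{1,2}$ Coulomb gauge. Since $F^+$ is bounded, the linear estimate behind (\ref{interior}) improves this to $W^{1,3}$. The bounded spinor solves the Dirac equation weakly across the point, so bootstrapping applies there too. Removing points does not affect $w_2$, so $P'$ is admissible.

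Finally, $\|F_{A_j}^+\|_2$ converges to the corresponding norm of the limit, while $\|F_{A_j}^-\|_2$ can only drop. Thus $p_1(P') \geq p_1(P)$ by (\ref{CW}), with equality only if there is no concentration.
\end{proof}

\section{Modified Yamabe metrics}

The following lemma is the form of the modified Yamabe problem that we need; compare \cite{Gur00}, \cite{GL98}, \cite[Section 3]{CGZ}.

\begin{lemma} \label{modified}
Let $\alpha$ be a smooth two-form on $(M^4,g)$ with values in a Euclidean vector bundle, and suppose $Y(M^4,[g]) \geq \|\alpha\|_2 > 0$. Then one of the following holds:
\begin{enumerate}
\item there is a smooth metric $\tilde{g} \in [g]$ with $R_{\tilde{g}} > |\alpha|_{\tilde{g}}$ everywhere;
\item $Y(M^4,[g]) = \|\alpha\|_2$, and $\alpha$ is nowhere zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda$ be the lowest eigenvalue of $\mathcal{L} = -6\Delta_g + R_g - |\alpha|_g$. Since $|\alpha|_g$ is Lipschitz, there is a positive eigenfunction $u \in C^2$. By (\ref{Ydef}) and the Cauchy-Schwarz inequality,
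\begin{align*}
\lambda \|u\|_2^2 \geq \big( Y(M^4,[g]) - \|\alpha\|_2 \big) \|u\|_4^2 \geq 0.
\end{align*}
If $\lambda = 0$, equality holds throughout. Then $|\alpha|_g$ is a positive multiple of $u^2$, and (2) holds. If $\lambda > 0$, replace $u$ by a $C^2$-close smooth function. The metric $\tilde{g} = u^2 g$ then satisfies $R_{\tilde{g}} - |\alpha|_{\tilde{g}} = u^{-3}\mathcal{L}u > 0$.
\end{proof}

From now on $X = \CP\#\CP$ and $c_1(L) = (2,0)$. For $\ell \geq 0$, let $P_\ell$ be the admissible bundle on $X$ with
\begin{align*}
p_1(P_\ell) = -2 + 4\ell.
\end{align*}

\begin{corollary} \label{negative}
For every metric $g$ on $X$ and every smooth connection $A$ on $P_0$,
\begin{align*}
Y(X,[g]) \leq 4\sqrt6\, \|F_A^-\|_2.
\end{align*}
\end{corollary}

\begin{proof}
By (\ref{CW}), $F_A^- \not\equiv 0$. If the inequality fails, Lemma \ref{modified} gives a conformal metric with $R > 4\sqrt6|F_A^-|$. In this metric $D_A^*$ is injective, by (\ref{Wminus}) and Lemma \ref{algebra}. But $\operatorname{ind} D_A = -1$ by (\ref{index}).
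\end{proof}

\begin{proposition} \label{vanishing}
Suppose $Y(X,[g]) \geq 12\sqrt2\pi$. Then there are a metric $\tilde{g} \in [g]$ and a connection $B$ on $L$ for which (\ref{mono}) has no solution on any $P_\ell$, $\ell \geq 0$.
\end{proposition}

\begin{proof}
Choose $B$ with $\beta$ harmonic. Since $b_2^-(X) = 0$, the form $\beta$ is self-dual, and
\begin{align*}
\|\beta\|_2^2 = 4\pi^2 c_1(L)^2 = 16\pi^2.
\end{align*}
This form has a zero. Otherwise it would define an almost complex structure with $c_1^2 = 2\chi(X) + 3\tau(X) = 14$, and $14$ is not a sum of two squares. Applying Lemma \ref{modified} to $\alpha = 3\sqrt2\beta$, we find $\tilde{g} \in [g]$ with
\begin{align} \label{Rbeta}
R_{\tilde{g}} > 3\sqrt2\,|\beta|_{\tilde{g}}.
\end{align}

Suppose $(A,\Phi)$ solves (\ref{mono}) on $P_\ell$ for $(\tilde{g},B)$. If $\Phi \not\equiv 0$, then (\ref{Wplus}), (\ref{Rbeta}) and Lemma \ref{algebra} give
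\begin{align*}
\int |\mu(\Phi)|^2\,dv &\leq \int \Big( \sqrt2|\beta| - \frac{R}{4} \Big) |\Phi|^2\,dv \\
&< \frac{\sqrt2}{4} \int |\beta||\Phi|^2\,dv \leq \frac14 \|\beta\|_2 \|\mu(\Phi)\|_2 = \pi \|\mu(\Phi)\|_2.
\end{align*}
Hence $\|F_A^+\|_2^2 < \pi^2$, and this also holds when $\Phi \equiv 0$. By (\ref{CW}), $p_1(P_\ell) < 1$. Therefore $\ell = 0$ and
\begin{align*}
\|F_A^-\|_2^2 = 2\pi^2 + \|F_A^+\|_2^2 < 3\pi^2.
\end{align*}
Corollary \ref{negative} now gives $Y(X,[g]) < 4\sqrt6 \cdot \sqrt3\pi = 12\sqrt2\pi$, a contradiction.
\end{proof}

\section{A mod 2 invariant}

Fix $p \in (2,4)$; it will be taken close to $2$ in Lemma \ref{close}. Let $\cC$ be the space of $W^{1,p}$ pairs $(A,\Phi)$ on $P_0$ with $\Phi \not\equiv 0$, modulo $W^{2,p}$ gauge transformations. The action is free, because a parallel gauge transformation fixing a non-zero spinor is the identity. Thus $\cC$ is a Banach manifold. The map $\cF$ is a Fredholm section of a bundle of $L^p$-spaces over $\cC$, and its zeros have smooth representatives. By (\ref{dim}),
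\begin{align} \label{dimell}
d(P_\ell) = 1 - 6\ell,
\end{align}
so this section has index $1$.

A smooth Fredholm section of index $1$ with compact zero set has a localized Euler class in $H_1(\cC;\mathbb{Z}_2)$. We use its standard properties (see, for example, \cite{Bru96}; no orientations are needed mod $2$):
\begin{itemize}
\item It can be computed in any neighborhood of the zero set, and vanishes if there are no zeros.
\item It is invariant under Fredholm homotopies whose total zero set is compact.
\item Suppose the zero set is a manifold whose tangent spaces are the kernels of the linearization. Then the class is the image of the Poincar\'e dual of the top Stiefel-Whitney class of the cokernel bundle.
\end{itemize}

Call $(g,B)$ \emph{good} if (\ref{mono}) has no solution on $P_\ell$ for $\ell \geq 1$, and no solution with $\Phi \equiv 0$ on $P_0$. For a good pair the zero set of $\cF$ in $\cC$ is compact, by Proposition \ref{compact}. We denote its Euler class by $e(g,B)$.

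\begin{proposition} \label{invariance}
The class $e(g,B) \in H_1(\cC;\mathbb{Z}_2)$ is the same for all good pairs.
\end{proposition}

\begin{proof}
Join two good pairs by a path $(g_t,B_t)$, $0 \leq t \leq 1$, and identify the bundles $\Lambda^+$ and $S^\pm$ along it.

A solution with $\Phi \equiv 0$ is an anti-self-dual connection. By (\ref{CW}) there are none on $P_\ell$ for $\ell \geq 1$. Every connection on $P_0$ is irreducible, since a reduction would give a class of square $-2$ in $H^2(X;\mathbb{Z})$. The instanton moduli space of $P_0$ has expected dimension $-5$. By the Freed-Uhlenbeck generic metrics theorem \cite[\S 4.3]{DK90}, we may choose the path so that this space is empty for all $t$.

Now consider (\ref{pert}) with the perturbation $t(1-t)(T,K)$. We let $(T,K)$ range over a small ball in a separable Banach space of smooth perturbations which is dense in $C^\infty$. We claim that the linearization in $(A,\Phi,T,K)$ is onto at every solution with $0 < t < 1$.

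Let $x$ be a point where $\Phi(x) \neq 0$. As real representations of $SU(2)$, the fibers of $S^\pm \otimes E \otimes L$ are left vector spaces over the quaternions $\mathbb{H}$. Choose an $\mathbb{H}$-linear functional $h$ with $h(\Phi(x)) = 1$. The equivariant maps
\begin{align*}
T\Psi = h(\Psi)\psi, \qquad K(\Psi) = \sum_a \omega_a \otimes h(\Psi)\,\xi_a\,\overline{h(\Psi)}
\end{align*}
take arbitrary values at $\Psi = \Phi(x)$ as $\psi$ and $\xi_a$ vary. An element of the cokernel is smooth by elliptic regularity, so it must vanish wherever $\Phi \neq 0$. This set is dense, by unique continuation for $D_{A,B} - t(1-t)T$ \cite{Aro57}. The claim follows.

By the Sard-Smale theorem and (\ref{dimell}), for generic $(T,K)$ the solutions on $P_\ell$ with $0 < t < 1$ form a manifold of dimension $2 - 6\ell$. This is empty for all $\ell \geq 1$. By Proposition \ref{compact}, the zero set in $\cC \times [0,1]$ is then compact, and homotopy invariance applies.
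\end{proof}

We will recognize a non-zero class by the following lemma.

\begin{lemma} \label{loop}
For any $[A,\Phi] \in \cC$, the path $t \mapsto [A,e^{it}\Phi]$, $0 \leq t \leq \pi$, is a loop representing a non-zero class in $H_1(\cC;\mathbb{Z}_2)$.
\end{lemma}

\begin{proof}
The endpoints differ by the gauge transformation $-1$. The real lines $\det\ker D_A \otimes (\det\operatorname{coker} D_A)^*$ form a line bundle over $\cC$. Along the path $A$ is constant, and $-1$ acts on this line by $(-1)^{\operatorname{ind} D_A} = -1$. So the first Stiefel-Whitney class of the bundle is non-zero on the loop.
\end{proof}

\section{Monopoles on the connected sum}

The goal of this section is the following result.

\begin{proposition} \label{nonzero}
There is a good pair $(g,B)$ with $e(g,B) \neq 0$.
\end{proposition}

\subsection{The two summands}
Let $X_1$ and $X_2$ be copies of $(\CP,g_{FS})$. On $X_1$ take $L = \mathcal{O}(2)$ with its standard connection. On $X_2$ take $L$ trivial and flat. Admissible bundles on $\CP$ have $p_1 \equiv 1$ mod $4$.

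\begin{lemma} \label{first}
On $X_1$, the equations (\ref{mono}) have no solution with $p_1 > 1$. For $p_1 = 1$ there is exactly one solution $z_1 = (A_1,\Phi_1)$ up to gauge. Its stabilizer is trivial, and the linearization $\cD_1$ at $z_1$ is onto.
\end{lemma}

\begin{proof}
Let $b = \frac14|\beta|$. This is a constant, with $\int b^2\,dv = \pi^2$ and $R = 12\sqrt2\,b$. Write $\Phi = \Phi' + \Phi''$, where $\cl(i\beta)$ acts on the two components by $-4\sqrt2\,b$ and $4\sqrt2\,b$ respectively. For any pair $(A,\Phi)$, (\ref{Wplus}) and (\ref{CW}) give
\begin{align} \label{squares} \begin{split}
\|D_{A,B}\Phi\|_2^2 &+ \tfrac12\|F_A^+ - \mu(\Phi)\|_2^2 \\
&= \frac{\pi^2}{2}(p_1 - 1) + \int \Big( |\nabla\Phi|^2 + \tfrac12|F_A^-|^2 + 8\sqrt2\,b\,|\Phi''|^2 \Big)\,dv \\
&\quad + \frac12 \int \Big( \big( b - \sqrt2|\Phi|^2 \big)^2 + \big( |\mu(\Phi)|^2 - 2|\Phi|^4 \big) \Big)\,dv.
\end{split}
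\end{align}
All five integrands are non-negative, so a solution has $p_1 \leq 1$.

Now let $p_1 = 1$. Then
\begin{align} \label{split}
S^+ \otimes E \otimes L = (\Lambda^{0,0} \oplus \Lambda^{0,2}) \otimes (\mathcal{O} \oplus \mathcal{O}(1)),
\end{align}
and $\Phi'$ is the $\Lambda^{0,0}$-component. Let $A_1$ be the standard split connection, and let $\Phi_1$ be a constant section of $\Lambda^{0,0} \otimes \mathcal{O}$ with $\sqrt2|\Phi_1|^2 = b$. Every term on the right of (\ref{squares}) vanishes, so this is a solution.

Conversely, any solution has $\nabla\Phi = 0$, $\Phi'' = 0$ and $\sqrt2|\Phi|^2 = b$. Since $SU(2)$ acts simply transitively on spheres in $\mathbb{C}^2$, a unique gauge transformation takes $\Phi$ to $\Phi_1$. Then $(A - A_1)\Phi_1 = 0$, so $A = A_1$.

Finally, suppose $\cD_1(a,\phi) = 0$. At $z_1 + t(a,\phi)$ the left side of (\ref{squares}) is $O(t^4)$. Therefore
\begin{align*}
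\nabla\phi + a\Phi_1 = 0, \qquad \phi'' = 0, \qquad \operatorname{Re}\langle \phi,\Phi_1 \rangle = 0.
\end{align*}
The last two conditions say that $\phi = \xi\Phi_1$ for some section $\xi$ of the adjoint bundle. The first then gives $a = -d_{A_1}\xi$. Thus $(d^0)^* \oplus \cD_1$ is injective. Its index is $0$ by (\ref{dim}), so it is onto.
\end{proof}

\begin{lemma} \label{second}
On $X_2$, the equations (\ref{mono}) have no solution with $p_1 > -3$. For $p_1 = -3$ there is exactly one solution $z_2 = (A_2,0)$ up to gauge, and its stabilizer is $\{\pm1\}$. The cokernel $H$ of the linearization $\cD_2$ has real dimension two, and $-1$ acts on $H$ as $-\mathrm{Id}$.
\end{lemma}

\begin{proof}
Since $R > 0$ and $\beta = 0$, (\ref{Wplus}) forces $\Phi = 0$. So $A$ is anti-self-dual and $p_1 \leq -3$. For $p_1 = -3$, the instanton moduli space of $(\CP,g_{FS})$ is a single irreducible point $A_2$, at which $d_{A_2}^+$ is onto. It corresponds to the stable bundle $T\CP$; see \cite[\S 4.1]{DK90}, \cite{Kot91}.

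We have $\cD_2 = d_{A_2}^+ \oplus D_{A_2,B}$. The second summand is injective by (\ref{Wplus}) and has complex index $-1$. Hence $H$ is a complex line of spinors.
\end{proof}

\subsection{Approximate solutions}
Choose points $x_i \in X_i$ and oriented normal coordinates $x \in \mathbb{H}$ about them, and put $r = |x|$. Trivialize $E$ and $L$ near $x_i$ by radial parallel transport. Let $\chi$ be a cut-off function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Below, constants are independent of a small parameter $\delta > 0$, and $o(1)$ refers to $\delta \to 0$.

Use $\chi(r/\delta)$ to modify the data on $\{r \leq 2\delta\}$, so that on $\{r \leq \delta\}$ the metric is Euclidean, the connections $A_i$ and $B$ are trivial, and the spinor is zero. Call the resulting metrics $g_{i,\delta}$ and the pairs $z_{i,\delta}$. All curvatures stay bounded. The metrics converge in $C^1$, the connections in $C^0$, and the spinors in $L^s$ for every $s < \infty$. Consequently the linearizations $\cD_{i,\delta}$ converge to $\cD_i$ in the norm of operators $W^{1,p} \to L^p$.

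Form $X$ from the regions $X_i \setminus \{r \leq \delta^3\}$ by identifying the annuli $\{\delta^3 < r < \delta\}$ through $x \mapsto \delta^4 x^{-1}$. This map is conformal and preserves orientation. The \emph{middle sphere} $\{r = \delta^2\}$ divides $X$ into two \emph{halves} $X_i' = X_i \setminus \{r < \delta^2\}$. On $X_i'$ put
\begin{align*}
g_\delta = \Big( 1 + \chi(2r/\delta)\frac{\delta^4}{r^2} \Big)^2 g_{i,\delta}.
\end{align*}
Near the middle sphere this is the scalar-flat Schwarzschild metric, which is invariant under the identification. So $g_\delta$ is a smooth metric on $X$, and its scalar curvature is uniformly bounded. The connections on $L$ fit together to give a connection $B_\delta$ with uniformly bounded curvature.

Fix a lift of the identification to spinors. For $\rho \in SU(2)$, glue the trivializations of $E$ by the constant transition function $\rho$. The resulting bundle is isomorphic to $P_0$, and the $z_{i,\delta}$ define a pair $z_\rho = (A_\rho,\Phi_\rho)$ on it. The error $\cF(z_\rho)$ is $O(\delta^{-1})$ and is supported on a set of volume $O(\delta^4)$. Since $p < 4$,
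\begin{align} \label{error}
\|\cF(z_\rho)\|_p = o(1).
\end{align}
Acting by $1$ on $X_1$ and by $-1$ on $X_2$ identifies $z_\rho$ with $z_{-\rho}$. We thus have a map
\begin{align*}
\iota : \RP^3 = SU(2)/\{\pm1\} \to \cC, \qquad \iota(\pm\rho) = [z_\rho].
\end{align*}

\begin{lemma} \label{generator}
The map $\iota$ is injective on $H_1(\RP^3;\mathbb{Z}_2)$.
\end{lemma}

\begin{proof}
Let $u_t = \operatorname{diag}(e^{it},e^{-it})$ in the splitting $\mathcal{O} \oplus \mathcal{O}(1)$ of (\ref{split}). This gauge transformation is constant in the radial trivialization. It preserves the connection of $z_{1,\delta}$ and multiplies the spinor by $e^{it}$. Hence $\iota$ takes the generating loop $t \mapsto \pm\rho u_t$, $0 \leq t \leq \pi$, to the loop of Lemma \ref{loop}.
\end{proof}

Let $q = 4p/(4-p)$, so that $q > 4$, $q \geq 2p$ and $W^{1,p} \subset L^q$. Let $\cD_\rho$ be the linearization at $z_\rho$. For $s = (a,\phi)$, define
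\begin{align*}
\|s\|_* = \|s\|_q + \|\cD_\rho s\|_p,
\end{align*}
with norms taken in $g_\delta$. The expression $\cF(z_\rho + s) - \cF(z_\rho) - \cD_\rho s$ is pointwise quadratic in $s$, so
\begin{align} \label{quadratic}
\|\cF(z_\rho + s) - \cF(z_\rho) - \cD_\rho s\|_p \leq C\|s\|_q^2.
\end{align}

\begin{lemma} \label{close}
If $\delta$ is small, then $(g_\delta,B_\delta)$ is good. If $p$ is fixed close enough to $2$, every solution on $P_0$ is isomorphic to a pair $z_\rho + s$ with $\|s\|_* = o(1)$.
\end{lemma}

\begin{proof}
It suffices to consider a sequence of solutions $(A,\Phi)$ on bundles $P_\ell$, $\ell \geq 0$, with $\delta \to 0$. We may pass to subsequences.

\emph{Step 1: the limit.} By (\ref{maxprin}), $\Phi$ and $F_A^+$ are uniformly bounded. Hence $\ell$ and $\|F_A\|_2$ are bounded. As in Proposition \ref{compact}, the solutions converge off finite sets to solutions on admissible bundles $P_i'$ over $X_i$. Again no part of $\|F_A^+\|_2$ is lost in the limit. By (\ref{CW}) and Lemmas \ref{first} and \ref{second},
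\begin{align*}
-2 + 4\ell \leq p_1(P_1') + p_1(P_2') \leq 1 - 3.
\end{align*}
So $\ell = 0$, the limits are $z_1$ and $z_2$, and no energy is lost. Since $\Phi_1 \neq 0$, this proves the first assertion. It also shows that the convergence is smooth on compact subsets of $X_i \setminus \{x_i\}$.

\emph{Step 2: decay on the neck.} For $t \geq \delta^2$, let $N(t)$ be the union of the sets $\{\delta^2 \leq r \leq t\}$ in the two halves. Put $I(t) = \int_{N(t)} |F_A|^2\,dv$. By Step 1 we may fix $r_0$ so that $I(r_0)$ is as small as we wish for small $\delta$.

By Theorem \ref{Uhl}(ii), the Chern-Simons invariant of an $SU(2)$-connection on the unit sphere $S^3$ lies within $C\|F\|_2^2$ of an integer. The number $\frac{1}{8\pi^2}\int_{N(t)} \operatorname{tr}(F_A \wedge F_A)$ is small, and it is congruent mod $\mathbb{Z}$ to the difference of the invariants of the two boundary spheres. It is therefore bounded by $CtI'(t)$. Since $F_A^+$ is bounded, we obtain
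\begin{align*}
I(t) \leq C_0\,t I'(t) + Ct^4, \qquad \delta^2 \leq t \leq r_0,
\end{align*}
where $C_0 \geq 1$ is a universal constant. Integrating gives $I(t) \leq Ct^{2\gamma}$, with $\gamma = 1/(2C_0)$.

Fix $p' \in (2,3]$ with $2 - 4/p' < \gamma$. By the rescaled form of (\ref{interior}), the $L^{p'}$-norm of $F_A$ on an annulus $\{t \leq r \leq 2t\}$ is at most $Ct^{\gamma - 2 + 4/p'}$. Summing over dyadic annuli, we find $\|F_A\|_{p'} \leq C$. From now on we take $2 < p < p'$.

\emph{Step 3: the gluing parameter.} Apply Theorem \ref{Uhl}(ii), after rescaling, to the annulus $\{\delta^2/4 \leq r \leq 4\delta^2\}$. There we get $A = d + a$ with
\begin{align*}
\|\nabla a\|_{p'} + \delta^{-2}\|a\|_{p'} \leq C.
\end{align*}
Since $p < p'$, the Sobolev and H\"older inequalities give $\|a\|_q = o(1)$. Cut off $a$ so that it vanishes on $\{\delta^2/2 \leq r \leq 2\delta^2\}$. This changes $A$ by $o(1)$ in $L^q$.

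The restriction of the new connection to each half extends to $X_i$, flat on $\{r \leq 2\delta^2\}$ and with curvature bounded in $L^{p'}$. By Theorem \ref{Uhl}(ii) and the compactness of $W^{1,p'} \subset L^q$, these extensions converge in $L^q$ modulo gauge. The spinors are bounded, and they converge locally away from $x_i$ by elliptic estimates. Hence they also converge in $L^q$. By Step 1, we may choose the gauges so that the limits are $z_i$.

On the ball $\{r \leq 2\delta^2\}$, the flat extension is $d + u^{-1}du$ in the radial trivialization of $A_i$, with $\|du\|_q = o(1)$. As $q > 4$, the map $u$ differs from a constant by at most $C\delta^{2(1-4/q)}\|du\|_q$. A gauge transformation supported in this ball, and within $o(1)$ of the identity in $W^{1,q}$, therefore makes the connection trivial near $\{r \leq \delta^2\}$.

The two trivializations along the middle sphere are now both parallel, so they differ by a constant $\rho \in SU(2)$. We have written $(A,\Phi) = z_\rho + s$ with $\|s\|_q = o(1)$. By (\ref{error}) and (\ref{quadratic}), also $\|\cD_\rho s\|_p = o(1)$.
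\end{proof}

\subsection{A neighborhood of the approximate solutions}
On $X_i \setminus \{r \leq \delta^3\}$ we have $g_\delta = \Omega_i^2 g_{i,\delta}$, where $\Omega_i \geq 1$, and $\Omega_i \leq 2$ on $X_i'$. Let $J_i$ transfer sections from this region to $X$. It leaves forms unchanged, and it multiplies positive and negative spinors by $\Omega_i^{-3/2}$ and $\Omega_i^{-5/2}$ respectively.

Since $q > 4$ and $p > 2$, the map $J_i$ does not increase the $L^q$-norm on the domain of $\cD$ or the $L^p$-norm on its target. The operators $d_A^+$ and $D_{A,B}$ are conformally covariant, and $\Phi_\rho = 0$ wherever $\Omega_i \neq 1$. Hence
\begin{align} \label{intertwine}
\cD_\rho J_i = J_i \cD_{i,\delta}.
\end{align}

Let $\cE$ be the $L^p$-space in which $\cF(z_\rho)$ lies. For $\eta \in \cE$, let $\eta_i$ be $J_i^{-1}(\eta|_{X_i'})$, extended by zero to $X_i$. The description by pairs $(\eta_1,\eta_2)$ identifies these spaces for all $\rho$. For small $\delta$, the subspace
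\begin{align*}
\cE' = \{ \eta \in \cE : \eta_2 \perp H \}
\end{align*}
has codimension two.

Choose a bounded right inverse $Q_1 : L^p \to W^{1,p}$ of $\cD_1$, and a right inverse $Q_2$ of $\cD_2$ on $H^\perp$ commuting with the action of $-1$. Let $\zeta_i$ be a logarithmic cut-off function on $X_i$, equal to $1$ on $X_i'$ and to $0$ on $\{r \leq 2\delta^3\}$, with $\|d\zeta_i\|_4 = o(1)$. For $\eta \in \cE'$, set
\begin{align*}
Q_\rho\eta = J_1(\zeta_1 Q_1\eta_1) + J_2(\zeta_2 Q_2\eta_2).
\end{align*}
By (\ref{intertwine}), the convergence $\cD_{i,\delta} \to \cD_i$, and H\"older's inequality with $\frac1p = \frac14 + \frac1q$,
\begin{align} \label{inverse}
\|Q_\rho\eta\|_* \leq C\|\eta\|_p, \qquad \|\cD_\rho Q_\rho\eta - \eta\|_p \leq o(1)\|\eta\|_p.
\end{align}

Let $-1$ act on $SU(2) \times \cE$ by changing the signs of $\rho$ and of the spinor part of $\eta_2$. Define
\begin{align*}
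\mathcal{U}_\epsilon = \{ (\rho,\eta) \in SU(2) \times \cE' : \|\eta\|_p < \epsilon \} / \{\pm1\}.
\end{align*}

\begin{lemma} \label{chart}
Fix $\epsilon > 0$ small enough. For all small $\delta$, the map $(\rho,\eta) \mapsto [z_\rho + Q_\rho\eta]$ is a diffeomorphism from $\mathcal{U}_\epsilon$ onto an open subset of $\cC$ containing every zero of $\cF$.
\end{lemma}

\begin{proof}
Fix $\rho$. Let $\kappa$ be a fixed cut-off function, supported in the coordinate ball of $X_2$ and equal to $1$ near $x_2$. For $v \in \su$, the gauge transformation $\exp(\kappa v)$ over $X_2$ identifies the bundle with parameter $\rho' = e^{-v}\rho$ with the bundle with parameter $\rho$. Let $Z(v,\eta)$ be the image of $z_{\rho'} + Q_{\rho'}\eta$ under this identification, and put
\begin{align*}
\Theta(\xi,v,\eta) = \exp(\xi) \cdot Z(v,\eta) - z_\rho.
\end{align*}

We give $\xi \in W^{1,q}$ the norm $\|\xi\|_\infty + \|d_{A_\rho}\xi\|_q$. We regard $\Theta$ as a map into the completion $\mathcal{T}$ of the smooth sections in $\|\cdot\|_*$. No second derivatives of $\xi$ occur in $\cD_\rho\Theta$, since $d_A^+ d_A$ is multiplication by $F_A^+$. The pointwise product $L^q \times L^q \to L^p$ is uniformly bounded. So the first and second derivatives of $\Theta$ are bounded near the origin, uniformly in $\delta$ and $\rho$. The derivative at the origin is
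\begin{align*}
\Lambda(\xi,v,\eta) = d^0\xi + \hat{v} + Q_\rho\eta,
\end{align*}
where $\hat{v} = d^0(\kappa v)$ on $X_2'$ and $\hat{v} = 0$ on $X_1'$.

\emph{Step 1: $\Lambda$ is uniformly bounded below.} Let $s = \Lambda(\xi,v,\eta)$. Applying $\cD_\rho$ and using (\ref{equiv}), (\ref{error}) and (\ref{inverse}), we get
\begin{align} \label{lower}
\|\eta\|_p + \|d^0\xi + \hat{v}\|_q \leq C\|s\|_* + o(1)\big( \|\xi\|_\infty + |v| \big).
\end{align}
On each half we have
\begin{align} \label{Poincare}
\|\xi\|_{L^\infty(X_i')} \leq C\|d^0\xi\|_{L^q(X_i')}.
\end{align}
To see this, extend $\xi$ over $\{r < \delta^2\}$, with the $L^q$-norm of $d\xi$ controlled by its norm on the adjacent annulus. The operator $d^0 : W^{1,q}(X_i) \to L^q(X_i)$ at $z_i$ is bounded below, because the stabilizer is finite. The corresponding operators at $z_{i,\delta}$ converge to it in norm. Since $q > 4$, (\ref{Poincare}) follows.

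Apply (\ref{Poincare}) to $\xi$ on $X_1'$ and to $\xi + \kappa v$ on $X_2'$, and compare values on the middle sphere. This gives $\|\xi\|_\infty + |v| \leq C\|d^0\xi + \hat{v}\|_q$. The last term of (\ref{lower}) can thus be absorbed, and all the norms of $(\xi,v,\eta)$ are at most $C\|s\|_*$.

\emph{Step 2: $\Lambda$ is onto.} For fixed $\delta$, let $\mathcal{S} = \ker (d^0)^* \subset W^{1,p}$, and let $\Pi$ be the projection onto $\mathcal{S}$ along the image of $d^0$. The operator $\cD_\rho|_{\mathcal{S}}$ has index $1$. By (\ref{equiv}), $\cD_\rho \Pi Q_\rho$ differs from $\cD_\rho Q_\rho : \cE' \to \cE$ by a compact operator. The latter has index $-2$ by (\ref{inverse}). Hence $\Pi Q_\rho : \cE' \to \mathcal{S}$ is Fredholm of index $-3$.

It follows that $\Lambda : W^{2,p} \times \su \times \cE' \to W^{1,p}$ has index zero. It is injective by Step 1, so it is onto. By density and Step 1, $\Lambda$ is also an isomorphism onto $\mathcal{T}$ in the original norms, with uniformly bounded inverse.

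\emph{Step 3: the chart.} By the inverse function theorem, $\Theta$ is a diffeomorphism on a ball of uniform radius. The image of the $\epsilon$-ball contains the $c\epsilon$-ball, with $c > 0$ uniform. A $W^{1,q}$ gauge transformation between $W^{1,p}$ connections lies in $W^{2,p}$, and the same is true infinitesimally. So the map in the statement is a local diffeomorphism into $\cC$. By Lemma \ref{close}, its image contains every zero of $\cF$ when $\delta$ is small.

It remains to prove injectivity. An isomorphism from $z_{\rho'} + Q_{\rho'}\eta'$ to $z_\rho + Q_\rho\eta$ restricts to gauge transformations $u_i$ on the halves, which move $z_{i,\delta}$ by $O(\epsilon)$ in $L^q$. Extend them over the small balls as in Step 1. As $\epsilon,\delta \to 0$, they subconverge uniformly, and hence in $W^{1,q}$, to stabilizers of $z_i$. So for small $\epsilon$ and $\delta$, $u_1$ is close to $1$ and $u_2$ is close to $\pm1$.

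After acting on $(\rho',\eta')$ by $-1$ if necessary, both are close to $1$. Comparison on the middle sphere gives $\rho' = e^{-v}\rho$ with $v$ small. We then have $\Theta(\xi,v,\eta') = \Theta(0,0,\eta)$ for some small $\xi$, and therefore $v = 0$ and $\eta' = \eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nonzero}]
Take $(g,B) = (g_\delta,B_\delta)$. In the chart of Lemma \ref{chart}, write
\begin{align*}
\cF(z_\rho + Q_\rho\eta) = \eta + \mathcal{N}(\rho,\eta).
\end{align*}
By (\ref{error}), (\ref{quadratic}) and (\ref{inverse}), for small $\epsilon$ and $\delta$ we have
\begin{align*}
\|\mathcal{N}(\rho,0)\|_p = o(1), \qquad \|\partial_\eta \mathcal{N}\| \leq o(1) + C\epsilon \leq \tfrac12.
\end{align*}
The sections $\eta + t\mathcal{N}(\rho,\eta)$, $0 \leq t \leq 1$, are therefore Fredholm, and their zeros satisfy $\|\eta\|_p = o(1)$. On the zero set, $\eta$ is a Lipschitz function of $(\rho,t)$. So the total zero set is compact, and we may compute $e(g,B)$ at $t = 0$.

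At $t = 0$ the zero set is $\RP^3 = \{\eta = 0\}$, and the cokernel is $\cE/\cE' \cong H^*$. By Lemma \ref{second}, the cokernel bundle is the sum of two copies of the non-trivial real line bundle over $\RP^3$. Its second Stiefel-Whitney class is non-zero, and is Poincar\'e dual to the generator $[\RP^1]$. Hence $e(g,B) = \iota_*[\RP^1]$, which is non-zero by Lemma \ref{generator}.
\end{proof}

\section{The Proofs of Theorems A, B and C}

\begin{proof}[Proof of Theorem C]
The admissible bundles on $X$ with $p_1 \geq -2$ are the $P_\ell$, $\ell \geq 0$. If (\ref{mono}) had no solution on any of them, then $(g,B)$ would be a good pair with $e(g,B) = 0$. This contradicts Propositions \ref{invariance} and \ref{nonzero}.
\end{proof}

\begin{proof}[Proof of Theorem A]
If $Y(X,[g]) \geq 12\sqrt2\pi$, then the pair $(\tilde{g},B)$ of Proposition \ref{vanishing} contradicts Theorem C.
\end{proof}

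\begin{proof}[Proof of Theorem B]
Theorem A gives $\cY(X) \leq 12\sqrt2\pi$, and the lower bound in (\ref{GLbound}) gives equality. The inequality in Theorem A is strict, so the supremum is not attained.
\end{proof}

\end{document}
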